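\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\area}{\mathtt{area}}
\newcommand{\dinv}{\mathtt{dinv}}
\newcommand{\codinv}{\mathtt{codinv}}
\newcommand{\Cogen}{\mathtt{Cogen}}
\newcommand{\Ngen}{\mathtt{Ngen}}
\newcommand{\Mgen}{\mathtt{Mgen}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_T}
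\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\End}{End}

\title{Recursions for Hilbert schemes of non-reduced plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the colored Oblomkov--Rasmussen--Shende conjecture, for weight polynomials and in all $a$-degrees, for the curves $(y^n-x^m)^d=0$ with $\gcd(m,n)=1$ and for the curves $x^uy^v=0$. These correspond to all positive torus knots with an arbitrary symmetric color, and to the Hopf link with two arbitrary symmetric colors. The proof rests on a recursion for chains of lattices refined by a finite window, and uses a formula of Gorsky, Mazin and Vazirani in terms of invariant subsets.
\end{abstract}
\maketitle

\section{Introduction}

The punctual Hilbert schemes of a plane curve singularity are closely tied to the homology of its link. Let $\Bbbk$ be the field with $L$ elements, and let $0\ne F\in\Bbbk[[x,y]]$. For an ideal $I\subset\Bbbk[[x,y]]/(F)$ of finite codimension $\ell(I)$, let $\mu(I)$ be its minimal number of generators, and set
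\begin{equation}\label{eq:Z}
Z(F)=\sum_I q^{\ell(I)}\prod_{i=0}^{\mu(I)-1}(1+aL^i).
\end{equation}
The coefficient of $q^\ell a^j$ is $L^{\binom j2}$ times the number of points of the nested Hilbert scheme of pairs $I\supset J\supset(x,y)I$ of codimensions $\ell$ and $\ell+j$. Over $\mathbb C$ one uses weight polynomials in place of point counts. For reduced $F$, Oblomkov, Rasmussen and Shende \cite{ORS} conjectured that $Z(F)$ is, up to a monomial, the Poincar\'e series of the Khovanov--Rozansky homology of the link of $F$. The usual variables $q,t,a$ of that homology are related to ours by
$$
t^{-1}=T:=Lq .
$$
Maulik \cite{Mau} proved the specialization $L=1$. The full statement was checked for the $(2,m)$ torus knots in \cite{ORS} and for the $(3,m)$ torus knots in \cite{KT}.

The series \eqref{eq:Z} also makes sense for a non-reduced curve $F=\prod f_i^{d_i}$. The \emph{colored} conjecture predicts that it then computes the homology of the link whose $i$th component is colored by $\mathrm{Sym}^{d_i}$; see \cite{Luan,HJO1,HJO2}. To our knowledge, the only non-reduced curves with singular support for which this has been established are $xy^v=0$, by Luan \cite{Luan}. Huang, Jiang and Oblomkov \cite{HJO2} studied the curves $x^uy^v=0$ and, assuming the conjecture, predicted the $a=0$ part of the homology of the colored Hopf link. For colored torus knots the homology is known by the work of Hogancamp and Mellit \cite{HM}, and it is the Hilbert scheme side that was missing.

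The goal of this paper is to prove the colored conjecture for both families. Let $m,n\ge1$ be coprime and $(M,N)=(dm,dn)$. Write $(c;T)_d=\prod_{i=0}^{d-1}(1-cT^i)$. In Theorem \ref{thm:knots} we show that over every finite field
\begin{equation}\label{eq:main}
Z\big((y^n-x^m)^d\big)=\frac1{(q;T)_d}\sum_{\Delta}q^{\area(\Delta)}T^{\codinv(\Delta)}\prod_{k\in\Cogen(\Delta)}\big(1+aT^{\lambda_k(\Delta)}\big),
\end{equation}
where $\Delta$ runs over the finitely many $(M,N)$-invariant subsets of $\Z_{\ge0}$ containing $0,\dots,d-1$. The statistics are recalled in Section \ref{sec:comparison}. By \cite{HM,GMV}, the right hand side is the Poincar\'e series of the $\mathrm{Sym}^d$-colored $(m,n)$ torus knot, up to a monomial. In Theorem \ref{thm:hopf} we compute the homology of the $(\mathrm{Sym}^u,\mathrm{Sym}^v)$-colored Hopf link and show that its Poincar\'e series is
\begin{equation}\label{eq:hopf}
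Z(x^uy^v)=\frac{(-a;T)_v}{(q;T)_u(q;T)_v}\sum_{l=0}^v\gauss vl(qT^u)^{v-l}(q;T)_l\,(-aT^l;T)_u .
\end{equation}
The nested Hilbert schemes of these curves are defined over $\Z$, and both formulas are coefficientwise polynomial in $L$. By Katz's theorem \cite{Katz}, the same polynomials are the weight polynomials of the complex varieties. Our results concern weight polynomials, as in \cite{ORS}. The variant with Betti numbers used in \cite{Luan,HJO2} would follow from purity of the cohomology, which we do not prove.

Gorsky, Mazin and Vazirani \cite{GMV} refine a sum over invariant subsets by recording what is seen in a finite window, and shift the window to get a closed linear recursion which determines the sum. In Section \ref{sec:recursion} we give a linear recursion for sums over chains of lattices. Our window is a graded vector space with an operator and a covector, and the recursion (Theorem \ref{thm:recursion}) shows that blowing down acts linearly on a symmetric function attached to the curve. The induction on slopes in its proof follows the homogeneity arguments for $p$-adic orbital integrals, see \cite{DeB}.

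In Section \ref{sec:solving} we identify this linear map with the operator $\nabla$. The appearance of $\nabla$ is expected from \cite{GN,CD} and from the work of Kivinen and Tsai \cite{KTs} on orbital integrals, and induction on blow-ups was used in \cite{Mau}. Section \ref{sec:examples} contains examples. In Section \ref{sec:comparison} we deduce \eqref{eq:main} with the help of Mellit's shuffle theorem \cite{Mel}. In Section \ref{sec:hopf} we treat the Hopf link by a recursion on binary sequences in the style of \cite{EH,HM}.

\section{The recursion}\label{sec:recursion}

Let $\Lambda=\bigoplus_N\Lambda_N$ be the ring of symmetric functions in $X=X_1+X_2+\cdots$ over $\Q((q))$, and let $\Exp[zX]=\sum_kz^kh_k$. Inside plethystic brackets $q,t,T,L,z$ and an extra letter $\alpha$ are treated as variables. After a plethysm has been evaluated we put $\alpha=-a$.

\begin{definition}
For a finite $\Bbbk[y]$-module $W$, let $\chi_W\in\Lambda$ be the symmetric function in which the coefficient of $X_1^{\nu_1}\cdots X_r^{\nu_r}$ is the number of flags of submodules with successive quotients of dimensions $\nu_1,\dots,\nu_r$.
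\end{definition}

By definition $\chi_W[z]=z^{\dim W}$, and
\begin{equation}\label{eq:coproduct}
\chi_W[A+B]=\sum_{W'\subset W}\chi_{W'}[A]\,\chi_{W/W'}[B].
\end{equation}
Sums of this kind are always over submodules. If $y$ is nilpotent of Jordan type $\lambda$, then $\chi_W$ is the modified Hall--Littlewood function $L^{n(\lambda)}Q'_\lambda(X;L^{-1})$. In this case its principal specialization and Jing's formula \cite[Chapter III]{Mac}, \cite{Jing} read
\begin{gather}
\chi_W[1-\alpha]=(\alpha;L)_{\dim W/yW},\label{eq:principal}\\
\chi_{\Bbbk[y]/(y^k)\oplus W}=[z^k]\,\Exp[zX]\,\chi_W\big[LX+(1-L)/z\big]\qquad(k\ge\lambda_1).\label{eq:jing}
\end{gather}

Put $O=\Bbbk[[x]]$. Let $F\in O[y]$ be monic of degree $N$, possibly with multiple factors, and let $\cO_F=O[y]/(F)$. We call $F$ \emph{distinguished} if $F\equiv y^N\bmod x$.

\begin{definition}[cf.\ \cite{GORS,KT}]
Set
$$
\cF(F)=\sum_{I\subset\cO_F}q^{\ell(I)}\chi_{I/xI}\in\Lambda_N,
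$$
the sum being over ideals of finite codimension. The \emph{blow-down} of $F$ is $F^\downarrow=x^NF(x,y/x)$.
\end{definition}

If $F$ is distinguished, then $\cO_F=\Bbbk[[x,y]]/(F)$, and \eqref{eq:principal} gives
\begin{equation}\label{eq:ZF}
Z(F)=\cF(F)[1-\alpha].
\end{equation}

Let $V=\Bbbk((x))[y]/(F)$, and let $\eps:V\to\Bbbk((x))$ be the coefficient of $y^{N-1}$. A \emph{lattice} is a free $O$-submodule $E\subset V$ of rank $N$. We put $\ell(E)=\dim\cO_F/(E\cap\cO_F)-\dim E/(E\cap\cO_F)$.

\begin{lemma}\label{lem:eps}
Let $c\ge0$, and let $E$ be a lattice with $x^cyE\subset E$. Then $\eps(E)\subset O$ if and only if $x^{c(N-1)}E$ is an ideal of the subring $O[x^cy]\subset V$.
\end{lemma}

\begin{proof}
In the basis $1,y,\dots,y^{N-1}$, the matrix of the form $\eps(rs)$ has ones on the antidiagonal and zeros above it. So $\cO_F$ is self-dual, which is the case $c=0$. In general apply this case to $x^cy$, for which $\eps$ is replaced by $x^{-c(N-1)}\eps$.
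\end{proof}

\begin{definition}
A \emph{pattern} $\sigma$ consists of an integer $p\ge1$, a $p$-periodic sequence of integers $\nu_i\ge0$ with $\nu_1+\dots+\nu_p=N$, and a weakly increasing map $h:\Z\to\Z$ with $h(i+p)=h(i)+p$ and $h(i)\le i$. A \emph{chain} of type $\sigma$ is a decreasing sequence of lattices $(E_i)_{i\in\Z}$ such that
$$
E_{i+p}=xE_i,\qquad\dim E_i/E_{i+1}=\nu_i,\qquad yE_i\subset E_{h(i)},\qquad\eps(E_0)\subset O.
$$
We set $S_\sigma(F)=\sum q^{\ell(E_0)}$, summing over all chains of type $\sigma$.
\end{definition}

By Lemma \ref{lem:eps} all the lattices $E_0$ lie in one fixed lattice, so $S_\sigma(F)\in\Z((q))$. The same lemma, together with $\ell(O[xy])=\binom N2$, shows that
\begin{equation}\label{eq:ends}
S_\sigma(F)=\begin{cases}[X_1^{\nu_1}\cdots X_p^{\nu_p}]\,\cF(F)&\text{if }h(i)=i,\\[2pt]
q^{-\binom N2}[X_1^{\nu_1}\cdots X_p^{\nu_p}]\,\cF(F^\downarrow)&\text{if }h(i)=i-p.\end{cases}
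\end{equation}

The \emph{slope} of a pattern is $\lim_{k\to\infty}h^k(0)/(kp)\le0$. A pattern is \emph{reduced} if all $\nu_i>0$, and then $p\le N$. Any pattern can be made reduced by deleting repeated lattices. If $\pi:\Z\to\Z$ is the resulting renumbering, with $\pi(0)=0$, then the new map is $\bar h(j)=\max_{\pi(i)=j}\pi(h(i))$. This does not change $S_\sigma$, and it does not decrease the slope, because $\bar h\pi\ge\pi h$.

\begin{definition}
A \emph{window} of slope $m/n$ is a finite dimensional space $W=\bigoplus_{j\in\Z/n}W_j$ with an operator $\bar y$ of degree $m$ and a covector $\bar\eps\in W_0^*$. A \emph{flag function} on windows counts the flags of graded subspaces $W=W^0\supset\dots\supset W^l=0$ such that
$$
\bar yW^i\subset W^{i+1}\quad(0\le i<l),\qquad\bar\eps(W^s)=0,
$$
where $l$, $s$ and the graded dimensions of all $W^i$ are prescribed.
\end{definition}

In the ungraded case the next lemma is known from \cite{AH,FGT}.

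\begin{lemma}\label{lem:span}
Every $\Q$-valued function on the isomorphism classes of windows with nilpotent $\bar y$ and given graded dimension is a linear combination of flag functions.
\end{lemma}

\begin{proof}
We pass to the dual space. So we consider a graded space $U$ with a nilpotent homogeneous operator $y$ and a vector $v\in U_0$, and flags with $yU^i\subset U^{i+1}$ and $v\in U^s$. For any graded dimension $\mathbf d$, the span $\mathcal S$ of the flag functions is preserved by the operators
$$
(\mathsf A_{\mathbf d}\varphi)(U,v)=\sum_{U'\subset\ker y}\varphi(U/U',v),\qquad
(\mathsf B_{\mathbf d}\varphi)(U,v)=\sum_{U'\supset yU+\Bbbk v}\varphi(U',v),
$$
where $U'$ is graded, of dimension $\mathbf d$ in the first sum and of codimension $\mathbf d$ in the second.

Suppose that $U$ and $\widetilde U$ have the same graded dimension. Then any isomorphism $yU\to y\widetilde U$ of graded modules extends to an isomorphism $U\to\widetilde U$. Indeed, take matching homogeneous Jordan bases of $yU$ and $y\widetilde U$, prolong each chain by one step, and add chains of length one. Dually, any isomorphism $U/\ker y\to\widetilde U/\ker y$ lifts.

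We show that the indicator function $1_{(U,v)}$ lies in $\mathcal S$, by induction on $\dim U$ and then by descending induction on $b(U)=\dim\ker y=\dim U/yU$. The case $U=0$ is clear.

Suppose first that $v\in yU$. Let $\mathbf d$ be the dimension of $U/yU$. If $\mathsf B_{\mathbf d}1_{(yU,v)}$ is nonzero at $(\widetilde U,\tilde v)$, then $b(\widetilde U)\ge b(U)$. In case of equality the only term has $U'=y\widetilde U$, so the value is $1$ and $(\widetilde U,\tilde v)\cong(U,v)$ by the extension property. Hence $1_{(U,v)}\in\mathcal S$.

Now suppose that $v\notin yU$. Let $\mathbf d$ be the dimension of $\ker y$. The function $\mathsf A_{\mathbf d}1_{(U/\ker y,v)}$ equals $1$ at $(U,v)$. Every class in its support either has larger $b$, or has the form $(U,v+w)$ with $w\in U_0\cap\ker y$. The classes with $v+w\in yU$ were treated above. If $v+w\notin yU$, choose $\theta\in U_0^*$ vanishing on $yU$ with $\theta(v)=1$ and $\theta(v+w)\ne0$. Then $u\mapsto u+\theta(u)w$ is an automorphism taking $v$ to $v+w$. So again $1_{(U,v)}\in\mathcal S$.
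\end{proof}

\begin{theorem}\label{thm:recursion}
For every reduced pattern $\sigma$ there is a finite relation
$$
S_\sigma(F)=\sum_ic_iS_{\sigma_i}(F),\qquad c_i\in\Q[q^{\pm1}],
$$
valid for all monic $F\in O[y]$ of degree $N$, with the following property.
\begin{enumerate}
\item[(a)] If $\sigma$ has negative slope, then all $\sigma_i$ are reduced and have larger slope.
\item[(b)] If $\sigma$ has slope zero, then all $\sigma_i$ have $h=\mathrm{id}$.
\end{enumerate}
Moreover, the slope of $\sigma$ is a fraction with denominator at most $N$.
\end{theorem}

\begin{proof}
The map induced by $h$ on $\Z/p$ has a cycle, of some length $n\le p\le N$. List its preimage in $\Z$ in increasing order as $(i_j)_{j\in\Z}$, with $i_0<0\le i_1$. The map $h$ is an increasing bijection of this set, so $h(i_j)=i_{j+m}$ for some $m\le0$. Thus the slope is $m/n$.

Given a chain of type $\sigma$, put $E'_j=E_{i_j}$. Then
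\begin{equation}\label{eq:subchain}
E'_{j+n}=xE'_j,\qquad yE'_j\subset E'_{j+m},\qquad\eps(E'_1)\subset O.
\end{equation}
Any decreasing sequence satisfying \eqref{eq:subchain} has a window. Namely, $W_j=E'_j/E'_{j+1}$ is identified with $W_{j+n}$ through $x$, the operator $\bar y$ is induced by $y$, and $\bar\eps:W_0\to x^{-1}O/O=\Bbbk$ is induced by $\eps$.

If $i_j\le i\le i_{j+1}$, then $i_{j+m}\le h(i)\le i_{j+m+1}$. So $E_i$ and $E_{h(i)}$ correspond to subspaces of $W_j$ and $W_{j+m}$, and $yE_i\subset E_{h(i)}$ means that $\bar y$ maps the first into the second. Likewise, $\eps(E_0)\subset O$ means that $\bar\eps$ vanishes on $E_0/E'_1$. Hence the number of chains of type $\sigma$ refining $E'$ is a function $\varphi_\sigma$ of the window, and this function does not depend on $F$. Up to a fixed power of $q$,
\begin{equation}\label{eq:windowsum}
S_\sigma(F)=\sum_{E'}q^{\ell(E'_1)}\varphi_\sigma(W,\bar y,\bar\eps).
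\end{equation}

(a) Let $m<0$. Since $y$ is integral over $O$, the powers of $x^{-m}y^n$ tend to zero. This element induces $\bar y^n$, so $\bar y$ is nilpotent. By Lemma \ref{lem:span} it suffices to consider \eqref{eq:windowsum} with a flag function in place of $\varphi_\sigma$. Given a flag, let $E''_{jl+i}$ be the preimage of $W^i_j$ in $E'_j$, for $0\le i<l$. The conditions on $E'$ and on the flag are together equivalent to the dimension conditions and
$$
E''_{k+nl}=xE''_k,\qquad yE''_k\subset E''_{k+ml+1},\qquad\eps(E''_s)\subset O.
$$
Note that $ml+1\le0$. So, after shifting the index by $s$, we get all chains of some pattern of slope $(ml+1)/(nl)>m/n$. The difference $\ell(E'_1)-\ell(E''_s)$ is fixed. It remains to reduce this pattern.

(b) Let $m=0$, so that $n=1$. The function $\varphi_\sigma$ is a sum, over flags $W^\bullet$ of a fixed type, of the indicator functions of the conditions $\bar y\in\mathfrak h$ and $\bar\eps(W^s)=0$. Here $\mathfrak h\subset\End(W)$ is a subspace containing the stabilizer $\mathfrak p$ of the flag, because $h(i)\le i$. Take the Fourier transform in $\bar y$ with respect to the trace form. It sends $1_{\mathfrak h}$ to $|\mathfrak h|1_{\mathfrak h^\perp}$, and $\mathfrak h^\perp$ lies in the nilradical $\mathfrak p^\perp$. So the transform of $\varphi_\sigma$ is a $\Q$-valued invariant function supported on nilpotent operators. By Lemma \ref{lem:span} it is a combination of flag functions. Transforming back, we write $\varphi_\sigma$ as a combination of the functions counting flags with $\bar yW^i\subset W^i$ and $\bar\eps(W^s)=0$. As in (a), each of these turns \eqref{eq:windowsum} into the series of a pattern, now with $h=\mathrm{id}$.
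\end{proof}

\begin{corollary}\label{cor:linear}
There is a linear operator on $\Lambda_N$ which takes $\cF(F)$ to $\cF(F^\downarrow)$ for every monic $F\in O[y]$ of degree $N$.
\end{corollary}

\begin{proof}
Start from the second line of \eqref{eq:ends} and apply Theorem \ref{thm:recursion} repeatedly. Only finitely many slopes in $[-1,0]$ can occur, so the process ends with the series in the first line of \eqref{eq:ends}.
\end{proof}

\section{Solving the recursion}\label{sec:solving}

By Corollary \ref{cor:linear}, it is enough to understand the blow-down for a family of curves whose symmetric functions span $\Lambda_N$. We will use unions of smooth branches.

\subsection{Macdonald operators}

We use the standard operators of Macdonald theory, conjugated by $X\mapsto-X$. Let $H_\lambda=\widetilde H_\lambda[-X;q,t]$, where $\widetilde H_\lambda$ is the modified Macdonald polynomial. The boxes of $\lambda$ have weights $q^it^j$, those of the first column being $1,t,t^2,\dots$. Let $B_\lambda$ be the sum of the weights, and let $\nabla$ multiply $H_\lambda$ by their product. Put $\kappa=(1-q)(1-t)$ and
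$$
D_kg=[z^k]\,\Exp[zX]\,g[X-\kappa/z].
$$
We need the following known facts. They remain valid for $t=(Lq)^{-1}$, since $q^it^j\ne1$ for $(i,j)\ne(0,0)$.

\begin{enumerate}
\item[(M1)] \cite{Mac,GHT} The $H_\lambda$ form a basis, $D_0H_\lambda=(1-\kappa B_\lambda)H_\lambda$, and $H_{(1^d)}$ is proportional to $h_d[X/(1-T)]$. The coefficient of $H_\lambda$ in $p_1H_\mu$ is nonzero exactly when $\lambda$ is obtained from $\mu$ by adding a box.
\item[(M2)] (Macdonald--Koornwinder duality, see \cite{GHT}.) The $\Q((q))[\alpha]$-valued bilinear form defined by
$$
\langle H_\lambda,g\rangle=H_\lambda[1-\alpha]\;g[1-\alpha-\kappa B_\lambda]
$$
is symmetric.
\item[(M3)] If $g$ has degree at most $r$ and $g[1-\kappa B_\mu]=0$ for all $|\mu|\le r$, then $g=0$. This follows from \cite[Theorem I.1]{GHT}, which identifies these evaluations with the scalar products against $\widetilde H_\mu[X+1]$, up to an invertible operator preserving the degree filtration.
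\item[(M4)] \cite{BGLX,BS} There are operators $Q_{m,n}$, for $m\ge0$, $n\ge1$ and for $(m,n)=(1,0)$, which raise the degree by $n$ and satisfy
$$
Q_{1,k}=D_k,\qquad Q_{0,k}=\frac{h_k[(1-L)X]}{1-L},\qquad\nabla Q_{m,n}\nabla^{-1}=Q_{m+n,n}.
$$
Operators on the same ray commute. Every vector with positive entries is a sum $w+w'$ of primitive vectors in $\Z_{\ge0}^2$ with $\det(w,w')=\gcd(w+w')$, and for every such decomposition $Q_{w+w'}=\kappa^{-1}[Q_{w'},Q_w]$.
\end{enumerate}

For coprime $m,n$, let $\Theta_{m,n}:\Lambda\to\End(\Lambda)$ be the algebra homomorphism sending $Q_{0,k}\cdot1$ to $Q_{km,kn}$ for all $k$. In particular, $\Theta_{0,1}(g)$ is multiplication by $g$.

\begin{lemma}\label{lem:form}
\textup{(a)} For $m,n\ge1$ one has $\langle f,Q_{m,n}g\rangle=\langle Q_{n,m}f,g\rangle$. Hence, for coprime $m,n\geq 1$, the operators $\Theta_{m,n}(g)$ and $\Theta_{n,m}(g)$ are adjoint.

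\textup{(b)} If $g\in\Lambda_N$, $N\ge1$, and $\langle f,g\rangle=0$ for all $f$ of degree less than $N$, then $g=0$.
\end{lemma}

\begin{proof}
(a) By (M1) and (M2), $Q_{0,1}=p_1$ is adjoint to $Q_{1,0}-\alpha$. Scalars drop out of commutators. The commutator relations in (M4) are preserved if we exchange the two indices and reverse products. The claim follows by induction on $m+n$.

(b) We have $\sum_j(-\alpha)^j(e_j^\perp g)[1-\kappa B_\mu]=0$ for all $|\mu|<N$. By (M3), $e_j^\perp g=0$ for all $j\ge1$, and so $g=0$.
\end{proof}

\subsection{Adding a branch}

For an ideal $I\subset\cO_F$, its window is $W=I/xI$ with the covector $\bar\eps=\eps\bmod x$. Shifting the window gives the following identity.

\begin{lemma}\label{lem:shift}
One has
$$
\sum_Iq^{\ell(I)}\sum_{W'\subset W,\ \bar\eps(W')=0}\chi_{W'}[A]\,\chi_{W/W'}[B]=\cF(F)[qA+B].
$$
\end{lemma}

\begin{proof}
By Lemma \ref{lem:eps}, the submodules in question are $W'=xJ/xI$, where $J$ is an ideal with $xJ\subset I\subset J$. For fixed $J$, the module $I/xJ\cong W/W'$ is an arbitrary submodule of $J/xJ$, with quotient $J/I\cong W'$. Also $\ell(I)=\ell(J)+\dim W'$. Now apply \eqref{eq:coproduct}.
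\end{proof}

\begin{lemma}\label{lem:count}
Let $U$ be a finite $\Bbbk[y]$-module with $y$ nilpotent, and let $\bar\eps\in U^*$. Then
$$
(1-q)\sum_{j\ge0}q^j\,\sharp\{\eta\in U^*:\eta y^j=\bar\eps\}=\sum_{U'\subset U,\ \bar\eps(U')=0}T^{\dim U'}\chi_{U/U'}[1-q].
$$
\end{lemma}

\begin{proof}
Let $\psi$ be a nontrivial additive character of $\Bbbk$. The number of $\eta$ equals $\sum_{w\in\ker y^j}\psi(\bar\eps(w))$. So the left hand side is $\sum_{w\in U}q^{\dim\Bbbk[y]w}\psi(\bar\eps(w))$. Applying \eqref{eq:coproduct} to $U/\Bbbk[y]w$ with $A=q$ and $B=1-q$, we get
$$
q^{\dim\Bbbk[y]w}=\sum_{U'\ni w}q^{\dim U'}\chi_{U/U'}[1-q].
$$
Finally, $\sum_{w\in U'}\psi(\bar\eps(w))$ is $L^{\dim U'}$ if $\bar\eps(U')=0$, and is zero otherwise.
\end{proof}

\begin{proposition}\label{prop:branch}
If $F$ is distinguished of degree $N$ and $k>N$, then
$$
\cF\big((y^k-x)F\big)=\frac{T^N}{1-q}\,D_k\cF(F).
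$$
\end{proposition}

\begin{proof}
Put $\widetilde F=(y^k-x)F$ and $\Omega=\Bbbk((y))/\Bbbk[[y]]$. The residue identifies covectors on a finite $\Bbbk[[y]]$-module with homomorphisms to $\Omega$. Under this identification $\bar\eps$ becomes $r\mapsto y^{-N}(r\bmod x)$.

We first describe the ideals. In $\cO_F$ we have $y^k=xg$ with $g\in y\cO_F$, so $y^k-x$ and $x$ differ by a unit. Hence $\cO_{\widetilde F}$ is the fiber product of $\cO_F$ and $\Bbbk[[y]]$ over $\Bbbk[y]/(y^N)$. Rescaling the second factor by $y^{-N}$, we get an isomorphism of modules
$$
\cO_{\widetilde F}\cong\{(r,s)\in\cO_F\oplus\Bbbk((y)):s\equiv\bar\eps(r)\bmod\Bbbk[[y]]\},
$$
where $x$ acts on $\Bbbk((y))$ as $y^k$. An ideal $\widetilde I$ of finite codimension projects onto an ideal $I\subset\cO_F$ and meets the second summand in $y^j\Bbbk[[y]]$ for some $j\ge0$. Then $\ell(\widetilde I)=\ell(I)+j$. Given $I$ and $j$, the ideal $\widetilde I$ is determined by an arbitrary homomorphism $I\to\Bbbk((y))/y^j\Bbbk[[y]]$ lifting $\bar\eps$. Such a homomorphism kills $(y^k-x)I=xI$. Dividing it by $y^j$, we see that the ideals $\widetilde I$ correspond to the triples
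$$
(I,j,\eta),\qquad\eta:W=I/xI\to\Omega,\qquad y^j\eta=\bar\eps,
$$
and that $\widetilde I\cong\{(r,s)\in I\oplus\Bbbk((y)):s\equiv\eta(r)\}$.

Next we find $\widetilde W=\widetilde I/x\widetilde I$. The elements $(0,s)$ form a submodule $C\cong\Bbbk[y]/(y^k)$ with quotient $W$. Since $\Omega$ is injective, the embedding $(0,s)\mapsto y^{-k}s$ of $C$ extends to a homomorphism $\theta:\widetilde W\to\Omega$. If $(r,s)$ and $(gr,s')$ lie in $\widetilde I$, then $y^k(r,s)-x(gr,s')=(0,y^k(s-s'))$. Therefore
$$
y^k\theta(r,s)=\eta\big((1-g)r\big),
$$
where $1-g$ acts on $W$ as a unit of $\Bbbk[[y]]$. Let $c=\dim\eta(W)$. It follows that the image of $\theta$ is cyclic of length $k+c$. Also $y^{k+c}\widetilde W=0$, because $y^k\widetilde W\subset C$ and $\theta$ is injective on $C$. So the image splits off. The kernel of $\theta$ embeds in $\ker\eta$, and both have dimension $N-c$. Thus
$$
\widetilde W\cong\Bbbk[y]/(y^{k+c})\oplus\ker\eta .
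$$
By \eqref{eq:jing} and \eqref{eq:coproduct},
$$
\chi_{\widetilde W}=[z^k]\,\Exp[zX]\sum_{W'\subset\ker\eta}\chi_{W'}[LX-L/z]\;z^{-\dim W/W'}.
$$

Multiply this by $(1-q)q^j$ and sum over $j$ and $\eta$, using Lemma \ref{lem:count} for $U=W/W'$. Write $U'=W''/W'$ and sum over $W'\subset W''$ by \eqref{eq:coproduct}. The result is
$$
[z^k]\,\Exp[zX]\sum_{\bar\eps(W'')=0}\chi_{W''}\big[LX+(T-L)/z\big]\,\chi_{W/W''}\big[(1-q)/z\big].
$$
It remains to sum over $I$ by Lemma \ref{lem:shift}, and to note that
$$
q\big(LX+(T-L)/z\big)+(1-q)/z=T(X-\kappa/z).\qedhere
$$
\end{proof}

\subsection{Blowing down}

A sequence $\bk=(k_1,\dots,k_p)$ is called \emph{$C$-sparse} if $k_i>C+k_1+\dots+k_{i-1}$ for all $i$. We set
$$
\Pi_\bk=\prod_i(y-x^{k_i}),\qquad\Pi'_\bk=\prod_i(y^{k_i}-x),\qquad
v_\bk=\frac{T^{\sum_i(p-i)k_i}}{(1-q)^p}\,Q_{k_1,1}\cdots Q_{k_p,1}\cdot1 .
$$

\begin{lemma}\label{lem:sparse}
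Consider sequences $\bk$ of length $p$.
\begin{enumerate}
\item[(a)] For any $C\geq 0$, the $v_\bk$ with $C$-sparse $\bk$ span $\Lambda_p$.
\item[(b)] If $F$ is distinguished of degree $N$ and $\bk$ is $N$-sparse, then $Z(\Pi'_\bk F)=T^{pN}\langle v_\bk,\cF(F)\rangle$.
\item[(c)] If $\bk$ is $p$-sparse, then $\cF(\Pi_\bk)=v_\bk$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $Q_{k,1}=\nabla^kp_1\nabla^{-k}$. By (M1),
$$
Q_{k_1,1}\cdots Q_{k_p,1}\cdot1=\sum_\tau c_\tau\,w_1^{k_1}\cdots w_p^{k_p}H_{\mathrm{shape}(\tau)},\qquad c_\tau\ne0,
$$
where $\tau$ runs over standard tableaux of size $p$, and $w_i$ is the weight of the box labeled $p+1-i$. Different tableaux have different vectors $(w_1,\dots,w_p)$. The corresponding exponential functions of $\bk$ are linearly independent on $C$-sparse sequences, by the Vandermonde determinant applied to $k_p$, then to $k_{p-1}$, and so on. So a linear functional vanishing on these $v_\bk$ vanishes on all $H_\lambda$.

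(b) Apply Proposition \ref{prop:branch} with $k=k_1,\dots,k_p$ in turn. Then use \eqref{eq:ZF}, the identity $g[1-\alpha]=\langle1,g\rangle$, and Lemma \ref{lem:form}(a).

(c) We use induction on $p$, the case $p=0$ being trivial. Let $\bl$ be a $p$-sparse sequence of length less than $p$. Exchanging $x$ and $y$ gives $Z(\Pi'_\bl\Pi_\bk)=Z(\Pi'_\bk\Pi_\bl)$. By (b), the inductive assumption and (M2),
$$
\langle v_\bl,\cF(\Pi_\bk)\rangle=\langle v_\bk,v_\bl\rangle=\langle v_\bl,v_\bk\rangle .
$$
Now apply (a) and Lemma \ref{lem:form}(b).
\end{proof}

\begin{theorem}\label{thm:nabla}
For every monic $F\in O[y]$ of degree $N$ one has $\cF(F^\downarrow)=T^{\binom N2}\nabla\cF(F)$.
\end{theorem}

\begin{proof}
Let $\bk$ be $2N$-sparse of length $N$. Then $\bk+1=(k_1+1,\dots,k_N+1)$ is $N$-sparse. We have $\Pi_\bk^\downarrow=\Pi_{\bk+1}$, and $v_{\bk+1}=T^{\binom N2}\nabla v_\bk$ by (M4). By Lemma \ref{lem:sparse}, the operator of Corollary \ref{cor:linear} agrees with $T^{\binom N2}\nabla$ on a spanning set.
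\end{proof}

\begin{corollary}\label{cor:line}
One has $\displaystyle\cF(y^d)=\frac{(T;T)_d}{(q;T)_d}\,h_d\Big[\frac X{1-T}\Big]$.
\end{corollary}

\begin{proof}
Since $(y^d)^\downarrow=y^d$, the function $\cF(y^d)$ is an eigenvector of $\nabla$ with eigenvalue $t^{\binom d2}$. So it is proportional to $H_{(1^d)}$, and it remains to check that $\cF(y^d)[1]=1/(q;T)_d$.

This count is well known. For an ideal $I$ of $A=\Bbbk[[x,y]]$, let $\lambda_j$ be the codimension of $(I:y^{j-1})+yA$. Then $\lambda$ is a partition of $\ell(I)$, and $y^d\in I$ if and only if $\lambda_{d+1}=0$. Given $I'=(I:y)$ and $\lambda_1\ge\lambda_2$, we have $I=yI'+(g)$, where $g\in I'$ is any lift of $x^{\lambda_1}\in A/yA$, taken modulo $yI'$. There are $|(I':y)/I'|=L^{\lambda_2}$ choices. So the series is the sum of $q^{\lambda_1}T^{\lambda_2+\dots+\lambda_d}$ over partitions with at most $d$ parts, which is $1/(q;T)_d$.
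\end{proof}

Let $G\in O[y]$ be monic of degree $d$ with $G(0,0)\ne0$. For coprime $m,n$ we define $G_{m,n}$ by the Euclidean algorithm. We put $G_{0,1}=G$ and $G_{m+n,n}=G_{m,n}^\downarrow$, and for $m>n\ge1$ we let $G_{n,m}$ be the distinguished polynomial defining the germ $G_{m,n}(y,x)=0$. Then $G_{m,n}$ has degree $dn$, and $G_{m,n}(x,0)$ vanishes to order $dm$. For $G=(y-1)^d$ one gets $G_{m,n}=(y^n-x^m)^d$. Put
$$
\delta(M,N)=\tfrac12\big(MN-M-N+\gcd(M,N)\big).
$$

\begin{theorem}\label{thm:euclid}
One has $\cF(G_{m,n})=T^{\delta(dm,dn)}\,\Theta_{m,n}\big(\cF(G)\big)\cdot1$.
\end{theorem}

\begin{proof}
Write $M=dm$, $N=dn$ and $U_{m,n}=T^{\delta(M,N)}\Theta_{m,n}(\cF(G))$. We prove that for every $p\geq 0$ there is a $C$ such that
\begin{equation}\label{eq:represent}
\cF(G_{m,n}\Pi_\bk)=T^{Mp}\,U_{m,n}v_\bk
\end{equation}
for all $C$-sparse $\bk$ of length $p$. The theorem is the case $p=0$.

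For $(m,n)=(0,1)$ we have $\cO_{G\Pi_\bk}=\cO_G\times\cO_{\Pi_\bk}$. Ideals and flags split accordingly, so $\cF(G\Pi_\bk)=\cF(G)\cF(\Pi_\bk)$, and Lemma \ref{lem:sparse}(c) applies.

Assume \eqref{eq:represent} for $(m,n)$. By Theorem \ref{thm:nabla},
$$
\cF(G_{m+n,n}\Pi_{\bk+1})=T^{\binom{N+p}2+Mp}\,\nabla U_{m,n}v_\bk=T^{(M+N)p+\binom N2}\,\nabla U_{m,n}\nabla^{-1}v_{\bk+1}.
$$
Since $\delta(M+N,N)=\delta(M,N)+\binom N2$, this is \eqref{eq:represent} for $(m+n,n)$.

Finally, assume \eqref{eq:represent} for $(m,n)$ with $m>n$. Let $\bk$ and $\bl$ be sufficiently sparse, of lengths $p$ and $r<M+p$. Exchanging $x$ and $y$ gives $Z(\Pi'_\bl G_{n,m}\Pi_\bk)=Z(\Pi'_\bk G_{m,n}\Pi_\bl)$. By Lemma \ref{lem:sparse}(b) this reads
$$
T^{r(M+p)}\langle v_\bl,\cF(G_{n,m}\Pi_\bk)\rangle=T^{p(N+r)+Mr}\langle v_\bk,U_{m,n}v_\bl\rangle .
$$
By Lemma \ref{lem:form}(a), the element $\cF(G_{n,m}\Pi_\bk)-T^{Np}U_{n,m}v_\bk$ of $\Lambda_{M+p}$ is orthogonal to all these $v_\bl$. It vanishes by Lemmas \ref{lem:sparse}(a) and \ref{lem:form}(b). This is \eqref{eq:represent} for $(n,m)$.
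\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let us run the recursion for $N=2$. Let $A$ and $B$ be the coefficients of $X_1^2$ and $X_1X_2$ in $\cF(F)$. Let $\sigma$ and $\sigma'$ be the reduced patterns with $h(i)=i-1$ and $p=1,2$. Their slopes are $-1$ and $-1/2$. A nilpotent operator on a plane strictly lowers exactly one complete flag if it is nonzero, and all $1+L$ of them otherwise. Hence $S_\sigma=S_{\sigma'}-LA$.

The window of $\sigma'$ consists of two lines with maps in both directions, one of which must vanish. So $E_0$ or $E_1$ is stable under $y$. The first case contributes $(1+L)A$, the second contributes $q^{-1}(1+Lq^2)A$, and their intersection contributes $B$. Therefore
$$
[X_1^2]\,\cF(F^\downarrow)=qS_\sigma=(1+q+qT)A-qB.
$$
This agrees with Theorem \ref{thm:nabla}, since in our conventions $\nabla h_2=(q+t)h_2+e_2$ and $\nabla e_2=-qt\,h_2$. For $F=y^2-x$ we have $A=B=1/(1-q)$, and we get the series $(1+Lq^2)/(1-q)$ of the cusp.
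\end{example}

\begin{example}
For the double cusp $(y^2-x^3)^2$ we have $(M,N)=(6,4)$. The four subsets in \eqref{eq:main} have complements $\varnothing$, $\{2\}$, $\{3\}$, $\{2,3\}$, and their $\codinv$ is $0,2,3,4$. So
$$
Z\big((y^2-x^3)^2\big)\big|_{a=0}=\frac{1+L^2q^3+L^3q^4+L^4q^6}{(1-q)(1-Lq^2)} .
$$
The coefficient of $q^5$ is $1+L+2L^2+2L^3$. As a check, $\Bbbk[[x,y]]$ has $1+L+2L^2+2L^3+L^4$ ideals of codimension $5$. Those not containing $(y^2-x^3)^2$ are the $L^4$ ideals $(y^5,\,x-c_1y-\dots-c_4y^4)$.
\end{example}

\section{Comparison with colored torus knot homology}\label{sec:comparison}

Let $m,n\ge1$ be coprime and $(M,N)=(dm,dn)$.

\subsection{Invariant subsets}

Let $\mathcal I$ be the set of subsets $\Delta\subset\Z_{\ge0}$ which contain $0,\dots,d-1$ and are closed under adding $M$ and $N$. Following \cite{GMV}, put $\Ngen=\Delta\setminus(\Delta+N)$, $\Mgen=\Delta\setminus(\Delta+M)$, and
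\begin{gather*}
\area(\Delta)=\sharp(\Z_{\ge0}\setminus\Delta),\qquad\codinv(\Delta)=\sum_{r\in\Ngen}\sharp\big([r,r+M-1]\setminus\Delta\big),\\
\Cogen(\Delta)=\{k\in\Z\setminus\Delta:k+M,\,k+N\in\Delta\},\\
\lambda_k(\Delta)=\sharp\big(\Ngen\cap[k+N+1,k+N+M]\big).
\end{gather*}

\begin{theorem}[{\cite{HM}, \cite[Sections 4 and 5]{GMV}}]\label{thm:HM}
The Poincar\'e series of the $\mathrm{Sym}^d$-colored homology of the $(m,n)$ torus knot is
$$
\cP^d_{m,n}=\frac{t^{\binom d2}}{(q;T)_d}\sum_{\Delta\in\mathcal I}q^{\area(\Delta)}T^{\codinv(\Delta)}\prod_{k\in\Cogen(\Delta)}\big(1+aT^{\lambda_k(\Delta)}\big).
$$
\end{theorem}

In \cite{GMV} the subsets are shifted by $M+N-d$. They then have the window $0^{M+N-d}1^d$, and all elements of $\Cogen(\Delta)$ become nonnegative.

\subsection{Dyck paths}

Let $\mathcal D$ be the set of lattice paths from $(0,0)$ to $(M,N)$ which stay weakly above the diagonal and pass through all its lattice points. Such a path consists of $d$ blocks, numbered $b=0,\dots,d-1$, each of which is an $(m,n)$-Dyck path. An endpoint $(i,j)$ of a step in block $b$ gets the \emph{rank} $d(mj-ni)+b$. We label each step by the smaller of its two ranks. So a north step $r$ covers the interval $[r,r+M]$, and an east step $e$ covers $[e,e+N]$. The equalities $r=e+N$ and $e=r+M$ are impossible, since the steps of a block have distinct initial ranks and distinct final ranks.

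Let $\area(D)$ be the number of full squares between $D$ and the diagonal. Let $\dinv(D)$ be the number of pairs of an east step and a later north step whose intervals overlap. Equivalently, it counts the boxes above $D$ with $\frac{\mathrm{arm}}{\mathrm{leg}+1}\le\frac mn<\frac{\mathrm{arm}+1}{\mathrm{leg}}$. A north step $r$ \emph{attacks} a north step $r'$ if $r<r'<r+M$. Define the symmetric function
$$
\Gamma_D=\sum_wT^{\sharp\{(r,r'):\ r\text{ attacks }r',\ w(r)\ge w(r')\}}\prod_rX_{w(r)},
$$
where $w$ runs over the labelings of the north steps by positive integers which strictly increase up each column.

\begin{theorem}[\cite{Mel}]\label{thm:shuffle}
One has
$$
\Theta_{m,n}\Big((T;T)_d\,h_d\Big[\frac X{1-T}\Big]\Big)\cdot1=\sum_{D\in\mathcal D}q^{\area(D)}t^{\dinv(D)}\,\omega\Gamma_D .
$$
\end{theorem}

This is the compositional shuffle conjecture of \cite{BGLX} for the composition $(1^d)$, with $q$ and $t$ exchanged and $X$ replaced by $-X$. After the exchange, the function $C_{(1^d)}$ of \cite{BGLX} is $(T;T)_d\,e_d[X/(1-T)]$.

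Anderson's bijection \cite{And} attaches to block $b$ an $(m,n)$-invariant subset $\Delta_b\subset\Z_{\ge0}$ containing $0$. Setting $\Delta=\bigcup_b(d\Delta_b+b)$, we get a bijection $\mathcal D\to\mathcal I$. It preserves $\area$, and the labels of the north and east steps form the sets $\Ngen$ and $\Mgen$. The same paths appear in \cite{HLO} in connection with Quot schemes. The next lemma is standard for $d=1$, and we include a proof for all $d$.

\begin{lemma}\label{lem:paths}
If $D$ corresponds to $\Delta$, then
$$
\dinv(D)+\codinv(\Delta)=\delta(M,N),\qquad(\omega\Gamma_D)[1-\alpha]=\prod_{k\in\Cogen(\Delta)}\big(1+aT^{\lambda_k(\Delta)}\big).
$$
\end{lemma}

\begin{proof}
Looking at each residue class modulo $M$, we see that $\codinv(\Delta)$ counts the pairs $(r,e)\in\Ngen\times\Mgen$ with $e\ge r+M$. Also,
$$
\codinv(\Delta)=\sum_{i\in\Delta,\ j\notin\Delta}\big(1_{j-i\ge0}-1_{j-i\ge M}-1_{j-i\ge N}+1_{j-i\ge M+N}\big)
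$$
is symmetric in $M$ and $N$, so it counts the pairs with $r\ge e+N$ as well. Hence exactly $MN-2\codinv(\Delta)$ pairs $(r,e)$ overlap.

Let $\rho_0,\dots,\rho_{M+N}$ be the values of $mj-ni+\epsilon i$ at the consecutive vertices $(i,j)$ of $D$, for a small $\epsilon>0$. Using these values in place of ranks does not change which pairs $(r,e)$ overlap. Put $c_{ij}=1_{\rho_i>\rho_j}$. For $i<j$, the difference $c_{ij}-c_{i-1,j-1}$ vanishes unless the $i$th and $j$th steps have different directions and overlap. It then equals $1$ if the north step comes first, and $-1$ otherwise. The sum over $1\le i<j\le M+N$ telescopes to $M+N-d$, the number of vertices off the diagonal. So the number of overlapping pairs is also $2\dinv(D)+M+N-d$. This proves the first identity.

For the second we use superization \cite[Section 2.4]{HHLRU}. It computes $(\omega\Gamma_D)[1-\alpha]$ by the sum defining $\Gamma_D$, over an alphabet of two letters $\bar1<1$ of weights $1$ and $a$. Of two steps labeled $\bar1$, the one of smaller rank is regarded as having the smaller label. Thus the letter $1$ can occur only at the tops of columns, in any subset of them. An attacking pair $(r,r')$ contributes $T$ exactly when $w(r)=1$. So the sum is the product, over the tops $r$ of columns, of $1+aT^{\sharp\{r':\ r\text{ attacks }r'\}}$. A north step $r$ is at the top of its column if and only if $r+M\notin\Ngen$, that is, $k=r-N\in\Cogen(\Delta)$. In this case it attacks $\lambda_k(\Delta)$ steps.
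\end{proof}

\begin{theorem}\label{thm:knots}
Formula \eqref{eq:main} holds for all coprime $m,n\geq 1$, all $d\ge1$ and all finite fields. Equivalently,
$$
Z\big((y^n-x^m)^d\big)=t^{-\binom d2}\,\cP^d_{m,n}\qquad\text{at }t=(Lq)^{-1}.
$$
\end{theorem}

\begin{proof}
Take $G=(y-1)^d$. The substitution $y\mapsto y+1$ shows that $\cF(G)=\cF(y^d)$. By Corollary \ref{cor:line} and Theorems \ref{thm:euclid} and \ref{thm:shuffle},
$$
\cF\big((y^n-x^m)^d\big)=\frac1{(q;T)_d}\sum_{D\in\mathcal D}q^{\area(D)}T^{\delta(M,N)-\dinv(D)}\,\omega\Gamma_D .
$$
Now apply \eqref{eq:ZF}, Lemma \ref{lem:paths} and Theorem \ref{thm:HM}.
\end{proof}

\section{Two colors}\label{sec:hopf}

For the Hopf link with both components colored, we have to compute the homology as well. We work with complexes of Soergel bimodules over $\Q$ which are bounded above and have finitely generated terms. A braid stands for its Rouquier complex, normalized as in \cite{HM}, and strands are numbered from right to left. Let $\cP(C)$ be the Poincar\'e series of the triply graded homology $\mathrm{HHH}(C)$ of the closure of $C$. The shift $t$ has homological degree $2$, while $q$ and $a$ have degree $0$. We call $C$ \emph{even} if $\mathrm{HHH}(C)$ lies in even homological degrees.

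Let $\bJ_{n+1}=\sigma_n\cdots\sigma_1\sigma_1\cdots\sigma_n$. By \cite{Hog,EH,HM} there are complexes $\bP_n$ and $\bK_n$ on $n\geq 0$ strands, trivial for $n=0$, with the following properties.
\begin{enumerate}
\item[(K1)] Both $\bP_n$ and $\bK_n$ absorb braids on $n$ strands from either side. Also $\bP_n\bP_n\simeq\bP_n$ and $\bK_n\bP_n\simeq\bK_n$.
\item[(K2)] Closing the rightmost strand of $\bK_{n+1}$ gives $(t^n+a)\bK_n$.
\item[(K3)] $\bK_n\bJ_{n+1}$ is homotopy equivalent to a cone $T^n(\bK_{n+1}\to q\bK_n)$.
\end{enumerate}
We normalize $\bK_1$ to be the Koszul complex in one variable, so that (K2) and (K3) hold for $n=0$ too. The versions of (K3) with the extra strand on the left and on the right are conjugate, by (K1). A component is colored by $\mathrm{Sym}^n$ by taking its $n$-cable and inserting the projector $\bP_n$.

The next lemma plays the role of the cycles in the recursion of \cite{GMV}.

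\begin{lemma}\label{lem:cycle}
Let $C$ be a complex on at least $n$ strands such that $\bK_nC$ is even. Then $\bK_i\bP_nC$ is even for $0\le i\le n$, and
$$
\cP(\bK_i\bP_nC)=\cP(\bK_nC)\prod_{j=i}^{n-1}\frac{T^j}{1-qT^j}.
$$
\end{lemma}

\begin{proof}
Put $Y_i=\mathrm{HHH}(\bK_i\bP_nC)$. We use descending induction on $i$, the case $i=n$ being (K1). For $i<n$ we have $\bP_n\simeq\bJ_{i+1}\bP_n$, so (K3) gives a long exact sequence with consecutive terms $qT^iY_i$, $Y_i$, $T^iY_{i+1}$. As $Y_{i+1}$ is even, the dimension of the odd part of $Y_i$ in any degree is at most its dimension in that degree shifted by $q^{-1}t^i$. Iterating, we reach a degree in which $Y_i$ vanishes. Indeed, $Y_i$ is bounded above in homological degree, and in each homological degree it is bounded below in $q$. So $Y_i$ is even, the sequence breaks into short exact sequences, and the formula follows.
\end{proof}

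\begin{theorem}\label{thm:hopf}
The homology of the positive Hopf link colored by $(\mathrm{Sym}^u,\mathrm{Sym}^v)$ lies in even degrees. Its Poincar\'e series is the right hand side of \eqref{eq:hopf}, and at $t=(Lq)^{-1}$ it equals $Z(x^uy^v)$.
\end{theorem}

\begin{proof}
Let $\bP$ be the projector $\bP_v$ placed on the strands $u+1,\dots,u+v$. The colored link is the closure of $\bP_u\bP\,\bJ_{u+1}\cdots\bJ_{u+v}\bP$, since $\bP$ absorbs the full twist of its strands. For $0\le l\le j\le v$ put
$$
C_{l,j}=\bP\,\bK_{u+l}\,\bJ_{u+j+1}\cdots\bJ_{u+v}\,\bP .
$$
For $j<v$ we have $\bJ_{u+j+1}=\beta\,\bJ_{u+l+1}\,\beta'$, where $\beta,\beta'$ are braids on the strands $u+l+1,\dots,u+j+1$. They commute with $\bK_{u+l}$ and with the later $\bJ$'s, and they are absorbed by $\bP$. So (K3) gives the recursion
$$
C_{l,j}\simeq T^{u+l}\big(C_{l+1,j+1}\to q\,C_{l,j+1}\big).
$$
Hence $C_{0,0}$ is an iterated cone whose terms are labeled by binary sequences of length $v$. The sequences with $l$ ones give copies of $C_{l,v}$, with total weight $T^{uv+\binom l2}q^{v-l}\gauss vl$.

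Closing the first $u$ strands of $C_{l,v}$ gives $\prod_{i=l}^{l+u-1}(t^i+a)\,\bP_v\bK_l\bP_v$, whose closure is computed by Lemma \ref{lem:cycle} and (K2). We find that $C_{l,v}$ is even, and
$$
\cP(C_{l,v})=t^{ul+\binom u2}(-aT^l;T)_u\cdot t^{\binom l2}\,\frac{(-a;T)_v\,(q;T)_l}{(q;T)_v}.
$$
So $C_{0,0}$ is even, and its series is the sum of these contributions. By Lemma \ref{lem:cycle}, replacing $\bK_u$ by $\bP_u$ preserves evenness and multiplies the series by $T^{\binom u2}/(q;T)_u$. This gives the right hand side of \eqref{eq:hopf}.

We turn to the Hilbert schemes. For a sufficiently sparse $\bk$ of length $u$, Lemma \ref{lem:sparse} gives $Z(\Pi'_\bk y^v)=T^{uv}\langle\cF(\Pi_\bk),\cF(y^v)\rangle$. An ideal of codimension $\ell$ contains $(x,y)^\ell$. So for distinguished $F$ the coefficients of $q^\ell$ in $Z(F)$ and in $\cF(F)$ depend only on $F$ modulo $(x,y)^{\ell+1}$ and modulo $x^{\ell+1}$, respectively, and the first statement holds for any $F$. Letting $k_1\to\infty$, we get
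$$
Z(x^uy^v)=T^{uv}\langle\cF(y^u),\cF(y^v)\rangle .
$$
Put $b=T^u$ and $(c)_j=(c;T)_j$. By Corollary \ref{cor:line} and the definition of the form, with $\kappa B_{(1^u)}=(1-q)(1-b^{-1})$,
\begin{align*}
\frac{(q)_u(q)_v}{(\alpha)_u}\,Z(x^uy^v)&=(T)_v\,h_v\Big[\frac{1-q+(q-\alpha)b}{1-T}\Big]\\
&=\sum_j\gauss vj(q)_j\,(qb)^{v-j}(\alpha/q)_{v-j}.
\end{align*}
Since $(\alpha)_v(\alpha T^l)_u=(\alpha)_u(\alpha b)_l(\alpha T^l)_{v-l}$, it remains to show that this sum equals
$$
\sum_l\gauss vl(qb)^{v-l}(q)_l\,(\alpha b)_l\,(\alpha T^l)_{v-l}.
$$
In the latter sum substitute the $q$-Vandermonde expansion
$$
(\alpha T^l)_{v-l}=\sum_{j\ge l}\gauss{v-l}{j-l}(qT^l)_{j-l}\,(\alpha/q)^{j-l}(\alpha/q)_{v-j}.
$$
For fixed $j$ we obtain the $j$th term of the former sum, multiplied by $\sum_l\gauss jl(\alpha b)^{j-l}(\alpha b)_l=1$.
\end{proof}

\end{document}
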